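# Dimension-free gap theorems for minimal submanifolds, mean curvature flow and Einstein manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a closed minimal submanifold $M^n$ of a unit sphere is totally geodesic if $\operatorname{Vol}(M)\le 1.07\operatorname{Vol}(\mathbb S^n)$, in every dimension and codimension. The gaps previously known in this generality tend to zero as $n\to\infty$. The same constant is a universal density threshold in Allard's regularity theorem and a universal entropy threshold for mean curvature flow. We also prove that the volume gaps for Einstein manifolds, Ricci-flat manifolds and Ricci shrinkers hold with an explicit constant independent of the dimension.

## 1. Introduction

### The problem and previous results

By Allard [Al], a minimal cone whose density is close enough to $1$ is a plane. White [Wh] proved the analogue for mean curvature flow, where density is replaced by the entropy
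$$\lambda(\Sigma^n)=\sup_{y\in\mathbb R^N,\ \sigma>0}(4\pi\sigma)^{-n/2}\int_\Sigma e^{-|x-y|^2/4\sigma}.$$
We consider the question whether these gaps are bounded below independently of dimension and codimension.

For hypersurfaces several sharp results are known.

- Round spheres minimize entropy among closed hypersurfaces [CIMW, BW, Z], and $\lambda(\mathbb S^n)\searrow\sqrt2$.
- Topologically nontrivial area-minimizing hypercones with isolated singularity have density greater than $\sqrt2$ [IW].
- The preprint [O] announces the Solomon–Yau conjecture: a Clifford product has least volume among the non-totally-geodesic minimal hypersurfaces of a sphere.

Much less is known in arbitrary codimension.

- Cheng, Li and Yau [CLY] proved $\operatorname{Vol}(M^n)\ge(1+\varepsilon_n)\operatorname{Vol}(\mathbb S^n)$ for non-totally-geodesic minimal $M\subset\mathbb S^N$, with $\varepsilon_n$ superexponentially small. Ge and Li [GL] recently obtained $\varepsilon_n=1/(110\,n(n+2)^2)$.
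- Wang and Xie [WX] proved bounds that improve with the codimension. They exceed the Clifford volume when $n\ge4$ and $M$ is linearly full in $\mathbb S^N$ with $N\ge 3n-1$. In fixed codimension their gap still tends to $0$ as $n\to\infty$.
- Colding and Minicozzi [CM] conjectured that $\mathbb S^n$ has least entropy among closed self-shrinkers in any codimension, which would give a dimension-free gap for such shrinkers. S. Wang [Wa] proved this for embedded two-spheres.

The same question arises in intrinsic geometry. The gap theorems of Anderson [An] for Ricci-flat manifolds and of Yokota [Y] for ancient Ricci flows and shrinkers have constants $\varepsilon(n)$ obtained by compactness. So does the volume gap for positive Einstein manifolds. See [HM] for an account, including explicit results in dimension four.

### Results

Put
$$\Lambda=\exp\Big(\frac3{16e}\Big)=1.0714\ldots$$

**Theorem A.** Let $M^n$, $n\ge2$, be a closed connected manifold minimally immersed in the unit sphere $\mathbb S^N$. If $M$ is not totally geodesic, then $\operatorname{Vol}(M)\ge\Lambda\operatorname{Vol}(\mathbb S^n)$.

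We parametrize ancient flows by backward time $\tau\in[0,\infty)$.

**Theorem B.** Let $\Sigma_\tau\subset\mathbb R^N$ be a smooth ancient mean curvature flow, properly immersed in space-time. If its second fundamental form is not identically zero, then $\sup_\tau\lambda(\Sigma_\tau)\ge\Lambda$. Moreover, every closed immersed submanifold of $\mathbb R^N$ of positive dimension has entropy at least $\Lambda$.

**Corollary C.**

1. A stationary integral varifold in a smooth Riemannian manifold is a smooth submanifold near every point of its support where the density is less than $\Lambda$.
2. A nonzero self-shrinking integral varifold with entropy less than $\Lambda$ is a multiplicity-one plane. Hence a unit-regular integral Brakke flow is smooth near every point where the Gaussian density is less than $\Lambda$.

**Theorem D.** The following hold for connected manifolds of every dimension.

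1. A closed Einstein manifold $L^m$ with $m\ge 2$ and $\operatorname{Ric}=(m-1)g$, other than the round sphere, has $\operatorname{Vol}(L)<(1-10^{-6})\operatorname{Vol}(\mathbb S^m)$.
2. A complete non-flat Ricci-flat manifold has asymptotic volume ratio less than $1-10^{-6}$.
3. A complete non-flat shrinker, normalized by $\operatorname{Ric}+\nabla^2f=g/2$ and $R+|\nabla f|^2=f$, has $(4\pi)^{-n/2}\int e^{-f}<1-10^{-6}$.
4. A complete non-flat ancient Ricci flow with bounded curvature on compact time intervals has $\inf_\tau\nu(g_\tau)<-10^{-6}$, where $\nu$ is Perelman's entropy.

These theorems determine the order of the gaps but not the sharp constants, and the Colding–Minicozzi conjecture remains open. The products $\mathbb S^k\times\mathbb S^k$ with $k\to\infty$ show that $\Lambda$ cannot be raised above $\sqrt2$, and that the factor in D(1) cannot be lowered below $\sqrt{2/e}$.

### Method

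We start from the key idea of Bernstein and Bhattacharya [BB], which has roots in [CLY] and in Huisken's monotonicity formula. The heat kernel of an $n$-dimensional space form is transplanted by the ambient distance function. A convexity property of that kernel gives a sign to its defect in the heat equation. This yields monotonicity and a comparison with the true heat kernel, and in [BB] rigidity follows when the defect vanishes.

We bound the defect from below near a point of maximal curvature. Ge and Li [GL] estimate a different defect near such a point by Taylor expansion, which costs powers of $n$. We average against the true heat kernel instead. The averages satisfy ordinary differential inequalities with no loss in the dimension. Section 5 combines this scheme with Bamler's formula [Ba] for the Nash entropy as a function of its base point.

## 2. Preliminaries

All tensor norms are full Hilbert–Schmidt norms.

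### Heat kernels

Let $g_\tau$, $0\le\tau\le T$, be a smooth family of metrics on a connected manifold $M$, with volume measures $\mu_\tau$. Since time runs backward, the heat equation is $\mathcal Du=0$. Throughout,
$$\mathcal D=\partial_\tau+\Delta,\qquad \sigma=T-\tau .$$
Let $K(x,\tau;y,s)$, $\tau<s$, be the minimal heat kernel. It is positive and solves $\mathcal DK=0$ in $(x,\tau)$. Write
$$\mathbb E^{x,\tau}_s\,q=\int_M q(y,s)K(x,\tau;y,s)\,d\mu_s(y).$$
We use three standard facts.

**(H1)** If $v\ge0$ is smooth on $M\times[0,T)$ and $\mathcal Dv\le0$, then for $s<T$
$$v(p,0)\ge\mathbb E^{p,0}_sv+\int_0^s\mathbb E^{p,0}_\tau(-\mathcal Dv)\,d\tau .$$
This follows from Duhamel's formula for the Dirichlet kernels of an exhaustion of $M$.

**(H2)** The semigroup property: $\mathbb E^{p,0}_\tau\big(x\mapsto\mathbb E^{x,\tau}_sq\big)=\mathbb E^{p,0}_sq$.

**(H3)** Suppose the metrics are complete with bounded geometry. Then $\mathbb E^{x,\tau}_s1=1$, and $\frac d{ds}\mathbb E^{x,\tau}_sq=\mathbb E^{x,\tau}_s\mathcal Dq$ whenever $q$, $\nabla q$ and $\mathcal Dq$ grow at most polynomially. This follows from Gaussian bounds for $K$ [CTY].

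The first lemma is a quantitative heat kernel comparison.

**Lemma 1.** Assume the setting of (H3). Let $\Phi(x,\tau;y)$ be smooth for $\tau<T$. Suppose that $\Phi\ge K(x,\tau;y,T)$ and that $\mathcal D\Phi=-Q\Phi$ in the variables $(x,\tau)$, with $Q\ge0$. Set
$$\bar Q(x,\tau)=\int_MQ(x,\tau;y)K(x,\tau;y,T)\,d\mu_T(y).$$
Then for every $p\in M$,
$$\log\int_M\Phi(p,0;y)\,d\mu_T(y)\ \ge\ \int_0^T\mathbb E^{p,0}_\tau\bar Q\,d\tau .$$

*Proof.* Fix $y$. Write $K=K(\cdot,\cdot\,;y,T)$ and $\ell=\log(\Phi/K)\ge0$. Since $\mathcal DK=0$,
$$-Q\Phi=\mathcal D(Ke^\ell)=e^\ell\big(\mathcal D(K\ell)+K|\nabla\ell|^2\big).$$
Hence $-\mathcal D(K\ell)\ge KQ$. Apply (H1) to $v=K\ell$, let $s\to T$, and integrate in $y$. This gives
$$\int_M(K\ell)(p,0;y)\,d\mu_T(y)\ge\int_0^T\mathbb E^{p,0}_\tau\bar Q\,d\tau .$$
By Jensen's inequality the left side is at most $\log\int Ke^\ell=\log\int\Phi$. ∎

### Two elementary inequalities

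**Lemma 2.** Let $\Pi,\Pi'$ be orthogonal projections of equal rank, and let $\beta=\operatorname{tr}(\Pi(I-\Pi'))$. Let $e_1,\dots,e_n$ be orthonormal in $\ker\Pi'$, and let $A_{ij}$ lie in the range of $\Pi'$. Then
$$\Gamma:=\sum_{i,j}|\Pi A_{ij}|^2-\sum_{i,j,k}\langle A_{ik},A_{jk}\rangle\langle\Pi e_i,\Pi e_j\rangle\ \ge\ |A|^2(1-2\beta).$$

*Proof.* The ranks agree, so $|(I-\Pi)\Pi'|^2=\operatorname{tr}((I-\Pi)\Pi')=\beta$. Thus the first sum is at least $(1-\beta)|A|^2$. The second sum is the inner product of two positive semidefinite matrices, whose traces are $|A|^2$ and $\sum|\Pi e_i|^2\le\beta$. It is therefore at most $\beta|A|^2$. ∎

On the simplex $\mathcal S=\{0<\tau<s<t<T\}$, the measure $\sigma^{-2}d\tau\,ds\,dt$ has mass $T/2$. After normalization $\tau$ is uniform on $(0,T)$, and given $\tau$, each of $s-\tau$, $t-s$ and $T-t$ has mean $\sigma/3$. Writing $\langle\cdot\rangle$ for the mean, we get
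$$\langle\sigma\rangle=\tfrac T2,\qquad\langle\sigma^2\rangle=\tfrac{T^2}3,\qquad\langle s\rangle=\tfrac{2T}3,\qquad\langle t-s\rangle=\langle T-t\rangle=\tfrac T6.\tag{1}$$
Jensen's inequality gives
$$\int_{\mathcal S}e^{F}\,\frac{d\tau\,ds\,dt}{\sigma^2}\ge\frac T2\,e^{\langle F\rangle}.\tag{2}$$

## 3. Proof of Theorem B

**Step 1: normalization.** We use the usual point selection (compare [Wh, P]). Fix $j\in\mathbb N$ and start at a point of space-time where $\kappa=|A|^2>0$. Consider the points of the flow within distance $j\kappa^{-1/2}$ and within backward time $j/\kappa$ of it. If one of them has $|A|^2>(1+1/j)\kappa$, move there and repeat. The step sizes are summable, so by properness the process stops.

Rescale at the final point and let $j\to\infty$. By interior estimates, a subsequence converges to a complete connected immersed flow $X:M^n\times[0,\infty)\to\mathbb R^N$ of bounded geometry, with
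$$\mathcal DX=0,\qquad |A|\le1,\qquad|A|(p,0)=1 .$$
By Fatou's lemma its entropy is at most $\lambda:=\sup_\tau\lambda(\Sigma_\tau)$.

For a closed submanifold $\Sigma$, run the flow to its first singular time and rescale at points where $|A|$ attains its running maximum. This gives a limit of the same kind. By Huisken's monotonicity its entropy is at most $\lambda:=\lambda(\Sigma)$. In both cases we must show $\lambda\ge\Lambda$.

**Step 2: the transplanted kernel.** Let $\Pi_{x,\tau}$ be the projection onto the normal space at $(x,\tau)$. Set
$$\Phi(x,\tau;y)=(4\pi\sigma)^{-n/2}\exp\Big(-\frac{|X(y,T)-X(x,\tau)|^2}{4\sigma}\Big).$$
An ambient function $G$ satisfies $\mathcal D(G(X,\tau))=\partial_\tau G+\operatorname{tr}_{TM}D^2G$. Hence $\mathcal D\Phi=-Q\Phi$ with
$$Q=\frac{|\Pi_{x,\tau}(X(y,T)-X(x,\tau))|^2}{4\sigma^2}.$$
For $0\le\varphi\in C_c(M)$, the function $v=\int\Phi\varphi\,d\mu_T(y)$ is nonnegative and satisfies $\mathcal Dv\le0$. Also $\liminf_{\tau\to T}v\ge\varphi$ locally uniformly. The maximum principle on compact domains gives $v\ge\mathbb E^{x,\tau}_T\varphi$, so $\Phi\ge K$. Lemma 1 yields
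$$\log\lambda\ge\int_0^T\mathbb E^{p,0}_\tau\bar Q\,d\tau.\tag{3}$$

**Step 3: a lower bound for the defect.** Fix $(x,\tau)$ and write $\Pi=\Pi_{x,\tau}$. Define
$$f=\Pi\big(X-X(x,\tau)\big),\qquad\beta(y,t)=\operatorname{tr}\big(\Pi(I-\Pi_{y,t})\big).$$
Then $\mathcal Df=0$, $|\nabla f|^2=\beta$ and $\nabla^2f=\Pi A$. In particular $\mathcal D|f|^2=2\beta$.

Since $\partial_\tau g=2\langle H,A\rangle$, the Gauss equation gives $(\operatorname{Ric}-\frac12\partial_\tau g)_{ij}=-\sum_k\langle A_{ik},A_{jk}\rangle$. Bochner's formula, Lemma 2 and $|A|\le 1$ now give
$$\mathcal D\beta=2\Gamma\ge2|A|^2-4\beta .$$
Put $a(t)=\mathbb E^{x,\tau}_t|f|^2$ and $b(t)=\mathbb E^{x,\tau}_t\beta$. Both vanish at $t=\tau$. By (H3),
$$a'=2b,\qquad b'\ge2\,\mathbb E^{x,\tau}_t|A|^2-4b.$$
Integrating,
$$\bar Q(x,\tau)=\frac{a(T)}{4\sigma^2}\ge\frac1{\sigma^2}\iint_{\tau<s<t<T}e^{-4(t-s)}\,\mathbb E^{x,\tau}_s|A|^2\,ds\,dt.\tag{4}$$

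**Step 4: conclusion.** The evolution equation of $|A|^2$ is [AB]
$$\mathcal D|A|^2=2|\nabla A|^2-2\sum_{\alpha,\gamma}\big(\langle A_\alpha,A_\gamma\rangle^2+|[A_\alpha,A_\gamma]|^2\big),$$
where the $A_\alpha$ are the shape operators. By the matrix inequality of Li and Li [LL], the sum is at most $\frac32|A|^4$. So $\mathcal D|A|^2\ge-3|A|^2$, and therefore $\mathbb E^{p,0}_s|A|^2\ge e^{-3s}$.

Insert (4) into (3), and use (H2), (1) and (2):
$$\log\lambda\ge\int_{\mathcal S}e^{-3s-4(t-s)}\frac{d\tau\,ds\,dt}{\sigma^2}\ge\frac T2e^{-8T/3}.$$
With $T=3/8$ the right side is $3/(16e)$. ∎

## 4. Proofs of Theorem A and Corollary C

The cone over $M$ is singular, so Theorem B does not apply to it. We transplant the heat kernel of $\mathbb S^n$ instead.

Write that kernel as $k_n(c,\sigma)$, where $c$ is the cosine of the distance, and let primes on functions of $c$ denote $\partial_c$. Then
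$$\partial_\sigma k_n=(1-c^2)k_n''-nc\,k_n',\qquad k_n'=2\pi e^{-n\sigma}k_{n+2}.\tag{5}$$
The second formula is the spherical form of Millson's identity. It follows by differentiating the Gegenbauer expansion. The next lemma takes the place of the convexity estimate used in [BB].

**Lemma 3.** For all $c\in[-1,1]$ and $\sigma>0$,
$$\frac{k_n''}{k_n}\ge\frac1{4\sigma^2}\exp\Big(-(n+1)\sigma-\frac{n^2+(n+2)^2}{24}\,\sigma^2\Big).$$

*Proof.* Let $u_j$ solve the heat equation on $\mathbb S^n$, with initial value the probability density proportional to $e^{jc}$. Then $v=u_j'/u_j$ equals $j$ at $\sigma=0$, and
$$\partial_\sigma v=(1-c^2)v''-(n+2)c\,v'+2(1-c^2)vv'-2cv^2-nv .$$
Regard $v$ as a smooth zonal function on $\mathbb S^{n+2}$. There the equation gives
$$\partial_\sigma v\ge\Delta v+2v\langle\nabla c,\nabla v\rangle-2v^2-nv.$$
By the maximum principle, $v$ is at least the solution of $\dot w=-2w^2-nw$ with $w(0)=j$. As $j\to\infty$, $u_j\to k_n$ smoothly for $\sigma>0$. Hence
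$$\frac{k_n'}{k_n}\ge\frac n{2(e^{n\sigma}-1)}=\frac{e^{-n\sigma/2}}{2\sigma}\cdot\frac{n\sigma/2}{\sinh(n\sigma/2)}\ge\frac1{2\sigma}\exp\Big(-\frac{n\sigma}2-\frac{n^2\sigma^2}{24}\Big),$$
where we used $\sinh y\le y\,e^{y^2/6}$. By (5), $k_n''/k_n=(k_n'/k_n)(k_{n+2}'/k_{n+2})$, and the lemma follows. ∎

### Proof of Theorem A

Let $X:M\to\mathbb S^N\subset\mathbb R^{N+1}$ be the immersion, so $\Delta X=-nX$. Let $A$ be its second fundamental form in the sphere. Let $\Pi_x$ be the projection of $\mathbb R^{N+1}$ onto the normal space of $M$ in the sphere at $x$. The metric is now independent of time.

Let $\kappa=\max|A|^2=|A|^2(p)>0$. Simons' identity [S] and the inequality of [LL] give $\Delta|A|^2\ge2n|A|^2-3|A|^4$. Consequently
$$\kappa\ge\frac{2n}3,\qquad\mathbb E^{p,0}_s|A|^2\ge\kappa\,e^{(2n-3\kappa)s}.\tag{6}$$

Set $c=\langle X(x),X(y)\rangle$ and $\Phi(x,\tau;y)=k_n(c,\sigma)$. We have $\Delta_xc=-nc$ and $|\nabla_xc|^2=1-c^2-|\Pi_xX(y)|^2$. By (5),
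$$\mathcal D\Phi=-Q\Phi,\qquad Q=\frac{k_n''}{k_n}\,|\Pi_xX(y)|^2\ge0 .$$
As in Step 2, $\Phi\ge K$. The same computation in the variable $y$ gives
$$\frac d{d\sigma}\int_Mk_n(c,\sigma)\,d\mu(y)=\int_Mk_n''\,|\Pi_yX(x)|^2\,d\mu(y)\ge0 .$$
Since $k_n\to1/\operatorname{Vol}(\mathbb S^n)$ as $\sigma\to\infty$, it follows that $\int\Phi\,d\mu\le\operatorname{Vol}(M)/\operatorname{Vol}(\mathbb S^n)$. Lemma 1 yields
$$\log\frac{\operatorname{Vol}(M)}{\operatorname{Vol}(\mathbb S^n)}\ge\int_0^T\mathbb E^{p,0}_\tau\bar Q\,d\tau.\tag{7}$$

Fix $x$, and put $f=\Pi_xX$ and $\beta(y)=\operatorname{tr}(\Pi_x(I-\Pi_y))$. The kernel of $\Pi_y$ is spanned by $T_yM$ and $X(y)$, so $\beta=|\nabla f|^2+|f|^2$. We have
$$\Delta f=-nf,\qquad\nabla^2f=\Pi_xA-fg,\qquad\operatorname{Ric}_{ij}=(n-1)g_{ij}-\sum_k\langle A_{ik},A_{jk}\rangle .$$
Since $A$ is trace-free, Bochner's formula gives
$$\Delta|\nabla f|^2=2\Gamma+2n|f|^2-2|\nabla f|^2,\qquad\Delta|f|^2=2|\nabla f|^2-2n|f|^2 .$$
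With Lemma 2 these become
$$\Delta\beta=2\Gamma\ge2|A|^2-4\kappa\beta,\qquad\Delta|f|^2=2\beta-2(n+1)|f|^2 .$$
Both $f$ and $\beta$ vanish at $x$. Integrating as in Step 3,
$$\mathbb E^{x,\tau}_T|f|^2\ge4\iint_{\tau<s<t<T}e^{-2(n+1)(T-t)-4\kappa(t-s)}\,\mathbb E^{x,\tau}_s|A|^2\,ds\,dt .$$

By Lemma 3, (H2) and (6), the right side of (7) is therefore at least $\kappa\int_{\mathcal S}e^{F}\sigma^{-2}d\tau\,ds\,dt$, where
$$F=(2n-3\kappa)s-4\kappa(t-s)-2(n+1)(T-t)-(n+1)\sigma-\frac{n^2+(n+2)^2}{24}\sigma^2 .$$
By (1),
$$\langle F\rangle=-\frac{8\kappa T}3+T\Big(\frac n2-\frac56-\frac{n^2+(n+2)^2}{72}\,T\Big).$$
Choose $T=3/(8\kappa)$, so that $T\le9/(16n)$ by (6). For $n\ge2$ we have $n^2+(n+2)^2\le5n^2$. The bracket is then at least $\frac n2-\frac56-\frac{5n}{128}>0$, so $\langle F\rangle\ge-1$. Now (2) gives
$$\log\frac{\operatorname{Vol}(M)}{\operatorname{Vol}(\mathbb S^n)}\ge\frac{\kappa T}{2e}=\frac3{16e}.\qquad∎$$

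### Proof of Corollary C

(1) By Allard's theorem, it suffices to show that a nonzero stationary integral cone $C^n\subset\mathbb R^N$ of density $\Theta<\Lambda$ is a multiplicity-one plane. We use induction on $n$.

If $n=1$, then $C$ consists of $2\Theta<3$ balanced rays, so it is a line.

Let $n\ge2$. A tangent cone to $C$ at a nonzero point splits off a line and has density at most $\Theta$. By induction it is a multiplicity-one plane. By Allard's theorem, the link of $C$ is a smooth closed minimal submanifold with multiplicity one and volume $\Theta\operatorname{Vol}(\mathbb S^{n-1})$. Each component is totally geodesic, by Theorem A if $n\ge3$ and trivially if $n=2$. Since $\Theta<2$, the link is a single great sphere.

(2) A self-shrinking $n$-varifold is stationary for the metric $e^{-|x|^2/2n}\delta$, and its densities are bounded by its entropy. By (1) it is a smooth properly embedded shrinker $\Sigma$ of multiplicity one. Theorem B, applied to $\sqrt{1+\tau}\,\Sigma$, shows that $\Sigma$ is a union of planes. Since $\Lambda<2$, it is one plane.

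For a Brakke flow, the entropy of a tangent flow equals the Gaussian density. A nonzero density below $\Lambda$ therefore equals $1$, and unit regularity applies. ∎

## 5. Proof of Theorem D

Perelman's entropy is
$$\nu(g)=\inf\Big\{\int\big(4\sigma|\nabla\varphi|^2+\sigma R\varphi^2-\varphi^2\log\varphi^2\big)-\frac n2\log(4\pi\sigma)-n\Big\},$$
where the infimum is over $\sigma>0$ and $\varphi\in C_c^\infty$ with $\int\varphi^2=1$.

The quadratic term in the evolution of curvature is [Br]
$$\mathcal Q(\mathrm{Rm})_{ijkl}=\sum_{p,q}\big(R_{ijpq}R_{klpq}+2R_{ipkq}R_{jplq}-2R_{iplq}R_{jpkq}\big).$$
Each contraction is a matrix product, so $|\mathcal Q(\mathrm{Rm})|\le5|\mathrm{Rm}|^2$ in every dimension. Hence a Ricci flow, $\partial_\tau g=2\operatorname{Ric}$, satisfies
$$\mathcal D|\mathrm{Rm}|^2\ge-10|\mathrm{Rm}|^3.\tag{8}$$

### 5.1 Two settings

We treat two kinds of Ricci flow $(M^n,g_\tau)$ together. Each has a base point $p$ and a weight $\chi$.

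**(F)** The flow is complete, ancient and of bounded geometry, with $|\mathrm{Rm}|\le1=|\mathrm{Rm}|(p,0)$. Put $\chi=1$ and $\nu_0=\inf_\tau\nu(g_\tau)$.

**(C)** The flow is the static Ricci-flat cone $dr^2+r^2g_L$ on $(0,\infty)\times L$. Here $L^{n-1}$ is closed, has $\operatorname{Ric}=(n-2)g_L$, and does not have constant curvature. In particular $n\ge5$. Put $\nu_0=\log(\operatorname{Vol}(L)/\operatorname{Vol}(\mathbb S^{n-1}))$.

In case (C), the Weyl tensor $W$ of $L$ satisfies $\Delta_LW+\mathcal Q(W)=2(n-2)W$. Thus
$$\Delta_L|W|^2\ge4(n-2)|W|^2-10|W|^3,\qquad\kappa:=\max|W|\ge\tfrac25(n-2)\ge\tfrac65.\tag{9}$$
Define
$$z=\frac{r^2}\kappa,\qquad\omega=\frac{|W|}\kappa,\qquad\chi=\frac z{1+z}.$$
Then $|\mathrm{Rm}|=\omega/z$ on the cone. Choose $p$ with $z(p)=\omega(p)=1$.

From now on $T=1/30$. In both cases define the pointed Nash entropy
$$\mathcal N(x,\tau)=-\int K\log K\,d\mu_T-\frac n2\log(4\pi\sigma)-\frac n2,\qquad K=K(x,\tau;\cdot\,,T).$$
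We use the known facts
$$\nu_0\le\mathcal N\le0,\qquad\mathcal D\mathcal N=\delta:=\frac n{2\sigma}-\int\frac{|\nabla_xK|^2}K\,d\mu_T.\tag{10}$$

The identity in (10) is Bamler's [Ba]. It follows from $\mathcal D(K\log K)=|\nabla K|^2/K$. Gaussian bounds and interior estimates justify differentiating under the integral.

In case (F), the inequalities in (10) hold because $\mathcal N$ is a time average of Perelman's $\mathcal W$-functional along the heat kernel [HN].

In case (C), the completed cone is an $\mathrm{RCD}(0,n)$ space [Ke] whose vertex has zero capacity. Its heat flow therefore conserves mass, does not increase Lipschitz constants, and satisfies two-sided Gaussian bounds and the Li–Yau inequality [J, JLZ]. By Li–Yau, $\mathcal N$ is nonincreasing in $\sigma$, and it tends to $0$ as $\sigma\to0$. By scaling, its limit as $\sigma\to\infty$ is its value at the vertex. There the heat kernel is $e^{-\nu_0}(4\pi\sigma)^{-n/2}e^{-r^2/4\sigma}$, so this limit is $\nu_0$.

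On the cone, (H3) holds provided also that $|q|+r|\nabla q|+r^2|\mathcal Dq|$ is bounded near the vertex. Indeed, a cutoff at $r=\epsilon$ then produces an error $O(\epsilon^{n-2})$. If $u$ solves the heat equation with data in $C_c^\infty(M)$, then $\nabla u$ is bounded, and interior estimates give $|\nabla^ju|\le C(1+r^{1-j})$. This covers every use of (H3) below.

**Lemma 4.** In both cases $\chi\le1$ and $\chi|\mathrm{Rm}|\le1$. Moreover,
$$2\chi\Delta\chi-14|\nabla\chi|^2-4\chi^2|\mathrm{Rm}|\ge-6,\qquad\mathbb E^{p,0}_s\big(\chi^2|\mathrm{Rm}|^2\big)\ge\frac1{18}\quad\text{for }s\le T.$$

*Proof.* In case (F) only the last claim needs proof, and (8) gives $\mathbb E^{p,0}_s|\mathrm{Rm}|^2\ge1-10s\ge2/3$.

In case (C) we have $\chi|\mathrm{Rm}|=\omega/(1+z)\le1$, $|\nabla z|^2=4z/\kappa$ and $\Delta z=2n/\kappa$. Therefore
$$\Delta\chi=\frac{2n}{\kappa(1+z)^2}-\frac{8z}{\kappa(1+z)^3}\ge0,\qquad14|\nabla\chi|^2=\frac{56z}{\kappa(1+z)^4}\le56\cdot\frac56\cdot\frac{27}{256}<5.$$
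Also $4\chi^2|\mathrm{Rm}|\le4z/(1+z)^2\le1$. This proves the pointwise inequality.

Write $\mathbb E=\mathbb E^{p,0}_s$. The function $1/z$ is positive and superharmonic, so $\mathbb E(1/z)\le1$ by (H1). By (9), $\Delta\omega^2\ge-10/z$, and hence $\mathbb E\omega^2\ge1-10s\ge2/3$. Next, $\Delta z\le5n/(n-2)\le25/3$, so $\mathbb E(1+z)\le41/18$. Hölder's inequality and $\omega^{2/3}\ge\omega^2$ give
$$\mathbb E\frac{\omega^2}{(1+z)^2}\ge\frac{(\mathbb E\,\omega^{2/3})^3}{(\mathbb E(1+z))^2}\ge\frac8{27}\Big(\frac{18}{41}\Big)^2>\frac1{18}.\qquad∎$$

### 5.2 The main estimate

**Proposition 5.** In both cases $\nu_0\le-\eta$, where $\eta=1.1\times10^{-6}$.

*Proof.* We bound the defect $\delta$ from below. Fix $(x,\tau)$ and an orthonormal basis at that point, and write $\mathbb E_s=\mathbb E^{x,\tau}_s$.

*Duality.* For $\varphi\in C_c^\infty(M;\mathbb R^n)$, let $u$ be the solution of $\mathcal Du=0$, $u(\cdot,T)=\varphi$, given by the heat kernel. Let $U$ be the matrix $\nabla u(x,\tau)$. Then $\operatorname{tr}U=\int\langle\nabla_x\log K,\varphi\rangle K\,d\mu_T$. Such $\varphi$ are dense in $L^2(K\,d\mu_T)$, so
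$$4\sigma^2\delta(x,\tau)=\inf_\varphi\big(2n\sigma-4\sigma\operatorname{tr}U+\mathbb E_T|u|^2\big).\tag{11}$$

Along a Ricci flow, in Uhlenbeck's moving frames, $\mathcal D\nabla u=0$ and $\nabla^2u$ solves the Lichnerowicz heat equation. Hence
$$\mathcal D|u|^2=2|\nabla u|^2,\qquad\mathcal D|\nabla u|^2=2|\nabla^2u|^2,\qquad\mathcal D|\nabla^2u|^2\ge2|\nabla^3u|^2-4|\mathrm{Rm}||\nabla^2u|^2.\tag{12}$$
Define
$$h(s)=\mathbb E_s|\nabla^2u|^2,\qquad d(s)=n-2\operatorname{tr}U+\mathbb E_s|\nabla u|^2,\qquad D(s)=\int_\tau^sd .$$
By (12), $d(s)=|U-I|^2+2\int_\tau^sh\ge0$ and $\mathbb E_T|u|^2\ge2\int_\tau^T\mathbb E_s|\nabla u|^2ds$. So (11) gives
$$\delta(x,\tau)\ge\inf_\varphi\frac{D(T)}{2\sigma^2}.\tag{13}$$

*The function $d$ controls the distance of $\nabla u$ from an isometry.* Let $\alpha_1\le\dots\le\alpha_n$ be the singular values of $\nabla u$, and put $\rho^2=\sum(\alpha_i-1)^2$.

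The function $q=\sum(\alpha_i^2+\epsilon)^{1/2}$ is the nuclear norm of the block matrix $(\nabla u,\sqrt\epsilon I)$. It is thus a smooth, convex, orthogonally invariant function of $\nabla u$. Since $\mathcal D\nabla u=0$, it satisfies $\mathcal Dq\ge0$. Applying (H3) and letting $\epsilon\to0$ gives $\mathbb E_s\sum\alpha_i\ge\sum\alpha_i(x,\tau)\ge\operatorname{tr}U$. Hence
$$\mathbb E_s\rho^2\le d(s).\tag{14}$$

*Curvature forces third derivatives.* Let $S_{ijk}=\nabla_i\nabla_j\nabla_ku$ and $\tilde S_{ijk}=S_{jik}$. Since $S$ is symmetric in $j,k$,
$$0\le\sum_{i,j,k}|S_{ijk}+S_{jki}+S_{kij}|^2=3|S|^2+6\langle S,\tilde S\rangle .$$
Thus $|S-\tilde S|^2\le3|S|^2$. By the Ricci identity,
$$|S-\tilde S|^2=\sum_{i,j,k}\Big|\sum_lR_{ijkl}\nabla_lu\Big|^2\ge\alpha_1^2|\mathrm{Rm}|^2.$$
Moreover $\alpha_1^2\ge\frac34-3(\alpha_1-1)^2$, because the difference is $(2\alpha_1-\frac32)^2$. Therefore
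$$|\nabla^3u|^2\ge\big(\tfrac14-\rho^2\big)|\mathrm{Rm}|^2.\tag{15}$$

*A differential inequality for $D$.* We combine (12) with
$$8\chi|\nabla\chi||\nabla^2u||\nabla^3u|\le\chi^2|\nabla^3u|^2+16|\nabla\chi|^2|\nabla^2u|^2,$$
and then use (15) and Lemma 4:
$$\begin{aligned}\mathcal D\big(\chi^2|\nabla^2u|^2\big)&\ge\chi^2|\nabla^3u|^2+\big(2\chi\Delta\chi-14|\nabla\chi|^2-4\chi^2|\mathrm{Rm}|\big)|\nabla^2u|^2\\&\ge\tfrac14\chi^2|\mathrm{Rm}|^2-\rho^2-6|\nabla^2u|^2 .\end{aligned}$$
Let $m(s)=\mathbb E_s(\chi^2|\mathrm{Rm}|^2)$. By (H3), (14) and $\chi\le1$,
$$h(s)\ge\int_\tau^s\big(\tfrac14m-d-6h\big).$$
Since $D''=2h$ and $2\int_\tau^sh\le D'$, this gives $D''+6D'+2D\ge\frac12\int_\tau^sm$. As $D\ge0$ and $s\ge0$, it follows that
$$(e^{3s}D)''\ge\frac12\int_\tau^sm.$$
Integrating twice, with $D(\tau)=0$ and $D'(\tau)\ge0$, we get
$$D(T)\ge\frac{e^{-3T}}4\int_\tau^T(T-s)^2m(s)\,ds .$$
The right side does not depend on $\varphi$. By (13),
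$$\delta(x,\tau)\ge\frac{e^{-3T}}{8\sigma^2}\int_\tau^T(T-s)^2\,\mathbb E^{x,\tau}_s\big(\chi^2|\mathrm{Rm}|^2\big)\,ds .$$

Finally apply (H1) to $v=-\mathcal N$, and use (10), (H2) and Lemma 4:
$$-\nu_0\ge-\mathcal N(p,0)\ge\int_0^T\mathbb E^{p,0}_\tau\delta\,d\tau\ge\frac{e^{-3T}}{18}\cdot\frac{T^2}{48}=\frac{e^{-1/10}}{777600}>\eta.\qquad∎$$

### 5.3 Conclusion

Note that $e^{-\eta}<1-10^{-6}$.

For part (1), suppose first that $L$ has constant curvature. Then it is a nontrivial quotient of $\mathbb S^m$ and has at most half its volume. Otherwise Proposition 5 applies in case (C).

For parts (2)–(4), consider the associated ancient flow and put $\nu_*=\inf_\tau\nu(g_\tau)$.

- In (2) the flow is static. By the sharp logarithmic Sobolev inequality [BKT], $e^{\nu_*}$ is at least the asymptotic volume ratio.
- In (3) the flow is $g_\tau=(1+\tau)\phi_\tau^*g$, where $\phi_\tau$ is generated by $-\nabla f/(1+\tau)$. By [LW], $e^{\nu_*}=(4\pi)^{-n/2}\int e^{-f}$.

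So it suffices to prove $\nu_*\le-\eta$, and we may assume $\nu_*>-\infty$.

Run the point selection of Section 3 with $\kappa=|\mathrm{Rm}|$, measuring distance at the time of the current point. The selected times stay in a compact interval, so the process stops in case (4). In case (2) the selected points stay in a compact set, so it also stops.

In case (3), the function $\sqrt{f\circ\phi_\tau}$ is $\frac12$-Lipschitz for $g_\tau$ and nonincreasing in $\tau$. It is therefore bounded along the selected points. Since $f$ is proper [CZ], the curvature is bounded along them, and again the process stops.

The bound $\nu\ge\nu_*$ gives noncollapsing [P]. By Shi's estimates and Hamilton's compactness theorem, the rescaled flows subconverge to a flow of type (F). The bound $\nu\ge\nu_*$ passes to the limit, because it is scale invariant and is tested on compactly supported functions. Proposition 5 now gives $\nu_*\le\nu_0\le-\eta$. ∎
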